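\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Fact}[Thm]{Fact}
\theoremstyle{definition}
\newtheorem{construction}[Thm]{Construction}

\newcommand{\E}{\mathbb E}
\newcommand{\co}{\omega_{\mathrm{co}}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\proofstep}[1]{\par\medskip\noindent\textit{#1}\enspace}

\title{Threshold Parallel Repetition for Commuting-Operator Strategies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Parallel repetition is now known to reduce the value of two-player games
exponentially when the players share finite-dimensional entanglement.
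The commuting-operator model allows strictly more: its strategies cannot in
general be approximated in finite dimensions, so these theorems do not bound
its value.

We prove exponential concentration in this model for every finite two-player
game and every question distribution. If the commuting-operator value is
$1-\varepsilon$, then the probability of winning at least a
$1-\varepsilon+\delta$ fraction of $n$ parallel instances is at most
$\exp\bigl(-c\,\delta^{9/2}\varepsilon^{-2}n/\ln(2|\cA|/\delta)\bigr)$.
Here $\cA$ is the answer set of either player and $c>0$ is an absolute
constant. In particular, the commuting-operator value of the repeated game
decays exponentially whenever $\varepsilon>0$. The same proof improves the
distribution-independent concentration rate for finite-dimensional strategies
from $\delta^5$ to $\delta^{9/2}$, up to a logarithm.
\end{abstract}

\section{Introduction}

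Let $G$ be a finite two-player game, and let $G^n$ be the game in which the
players must win $n$ independent instances played simultaneously. Quantum
players can be modeled in two ways. They may measure the two factors of a
finite-dimensional tensor product, which gives the value $\omega^*(G)$.
Alternatively, they may measure one system of arbitrary dimension, subject
only to the condition that Alice's operators commute with Bob's. This gives
the commuting-operator value $\co(G)\ge\omega^*(G)$. It is the value that
underlies the proof systems $\mathsf{MIP}^{\mathrm{co}}$~\cite{Lin25}.

For the first model, the analogue of Raz's theorem~\cite{Raz98} was
established recently~\cite{OAI26a}: if $\omega^*(G)<1$, then $\omega^*(G^n)$
is exponentially small in $n$. A threshold version followed~\cite{OAI26b}.
Neither result passes to the second model by taking limits. Indeed, there is
a game with $\omega^*(G)\le1/2$ and $\co(G)=1$~\cite{JNVWY20}. The repetition
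theorem used for $\mathsf{MIP}^{\mathrm{co}}$ in Ref.~\cite{Lin25} first
changes the game by adding anchor questions. This leaves the following
question about the game itself:
\begin{quote}
\emph{are commuting-operator players exponentially unlikely to win noticeably
more than a $\co(G)$ fraction of many parallel instances of $G$?}
\end{quote}
We show that the answer is yes for every game, with a rate that depends
neither on the question sets nor on the question distribution.

\subsection{Our results and consequences}

Write $\cA$ and $\cB$ for the answer sets of Alice and Bob. The model is
defined in Section~\ref{sec:model}. The following statement is
Theorem~\ref{thm:main} without its explicit constant.

\begin{Thm}[Main result]\label{thm:intro}
There is an absolute constant $c>0$ with the following property. Let
$\co(G)=1-\varepsilon$, let $0<\delta\le\varepsilon$, and let $n\ge1$. Then
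every commuting-operator strategy for $G^n$ satisfies
\[
 \Pr\bigl[\text{at least }(1-\varepsilon+\delta)n\text{ instances are won}\bigr]
 \le\exp\left(-\frac{c\,\delta^{9/2}\,n}{\varepsilon^2\ln(2|\cA|/\delta)}\right).
\]
\end{Thm}

\paragraph{Consequences.}
The choice $\delta=\varepsilon$ gives the parallel repetition bound
\[
 \co(G^n)\le
 \exp\left(-\frac{c\,\varepsilon^{5/2}\,n}{\ln(2|\cA|/\varepsilon)}\right).
\]
Smaller values of $\delta$ allow the completeness and soundness errors of a
commuting-operator proof system to be reduced together by plain repetition.
The decay also survives classical communication at a small positive rate.
Finally, our reduction maps finite-dimensional strategies to
finite-dimensional strategies, so Theorem~\ref{thm:intro} holds for
$\omega^*$ too. Section~\ref{sec:consequences} proves these statements.
We do not claim that the exponents are optimal.

\subsection{Prior works}

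\paragraph{Classical games.}
Raz's theorem~\cite{Raz98} was simplified in Ref.~\cite{Hol09}, which gives a
rate of order $\varepsilon^3/\ln(|\cA||\cB|)$. A threshold theorem is proved
in Ref.~\cite{Rao11}.

\paragraph{Finite-dimensional entanglement.}
Exponential decay was first obtained for special classes, including XOR
games~\cite{CSUU08}, projection games~\cite{DSV15}, games with independent
questions~\cite{JPY14,CWY15}, and anchored games~\cite{BVY17}.
Ref.~\cite{Yue16} proves polynomial decay for all games, and
Ref.~\cite{OAI26a} proves exponential decay. Ref.~\cite{Cubic26} lowers the
exponent of $\varepsilon$ in the rate to three; see also Ref.~\cite{Jai26}.
For thresholds, Ref.~\cite{OAI26b} obtains a rate of order
$\delta^5/(1+\ln(|\cA||\cB|))$ uniformly over question distributions, and a
rate cubic in $\delta$ for each fixed distribution.
Corollary~\ref{cor:finite} improves the first of these bounds and is
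incomparable with the second.

\paragraph{Commuting operators.}
The two quantum values agree for two-player XOR games, and commuting values
of multiplayer XOR games play a central role in Ref.~\cite{BM26}.
For general predicates, Ref.~\cite{Lin25} treats anchored games. We also
recall an unrefereed announcement, which we attribute to Vidick, of
exponential decay of $\co(G^n)$ with a larger exponent of $\varepsilon$ than
ours. We have not been able to verify that reference. If the recollection is
right, priority for the qualitative case $\delta=\varepsilon$ belongs to it.

\subsection{Proof techniques and comparison}

\paragraph{Proof technique.}
We allow each player to abort, and prove that this ability is of little use.
Consider a strategy for $m$ instances in which neither player aborts with
probability $P$. Let $f$ be the expected fraction of lost instances,
conditioned on this event. We show that
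\begin{equation}\label{eq:intro-post}
 \sqrt{1-\co(G)}\le\sqrt f+31\left(\frac{\ln(1/P)}{m}\right)^{1/4}.
\end{equation}
The threshold event in Theorem~\ref{thm:intro} cannot be recognized by either
player alone. However, local aborts can reweight the outcomes by the square
of any low-degree polynomial in the number of lost instances. A Chebyshev
polynomial concentrates the weight near the threshold event, and
\eqref{eq:intro-post} then bounds the probability of that event.

\paragraph{Comparison to prior work.}
We use Lin's approximation theorem~\cite{Lin23} to work in a von Neumann
algebra with a trace. The resolvent purification and its operator entropy
inequality (Fact~\ref{fact:resolvent}) come from Ref.~\cite{OAI26a}. We
condition on Alice's questions before a coordinate and Bob's questions after
it, as in Ref.~\cite{BBCR13}. Ref.~\cite{Sur26} exploits a cancellation
between neighboring coordinates under this conditioning for classical
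protocols. We use a cancellation of the same kind for operator entropies.

Our rounding step is a form of quantum correlated sampling~\cite{DSV15}. It
uses the idea of smooth spectral labels from Ref.~\cite{Cubic26}, and it is
analyzed through the joint spectral distribution of Ref.~\cite{Con76}.
Strategies with aborts are studied in Ref.~\cite{LLR12}. The square-root
saving that we get from Chebyshev polynomials is analogous to the saving that
Ref.~\cite{CWY15} gets from quantum search when the questions are independent.

\subsection{Organization of the paper}
\begin{description}
\item[Section~\ref{sec:model}] defines the strategies and collects the facts
that we use.
\item[Section~\ref{sec:main}] contains the formal theorem and a guide to its
proof.
\item[Sections~\ref{sec:aborts}--\ref{sec:proof}] carry out the proof.
\item[Section~\ref{sec:consequences}] gives the consequences.
\item[Appendix~\ref{app:facts}] proves the three operator facts.
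\end{description}

\section{Model and operator facts}\label{sec:model}

\subsection{Games and strategies}

A game $G$ consists of finite question sets $\mathcal X,\mathcal Y$, finite
answer sets $\cA,\cB$, a distribution $\mu$ on $\mathcal X\times\mathcal Y$,
and a predicate $V(x,y,a,b)\in\{0,1\}$. We discard questions whose marginal
probability is zero. A \emph{commuting-operator strategy} consists of a unit
vector $\psi$ in a Hilbert space and POVMs $\{A^x_a\}_a$ and $\{B^y_b\}_b$ on
that space such that every $A^x_a$ commutes with every $B^y_b$. Its
\emph{correlation} is $p(a,b\mid x,y)=\langle\psi,A^x_aB^y_b\psi\rangle$.
The value $\co(G)$ is the supremum of $\Pr[V(X,Y,A,B)=1]$ over these
strategies, where $(X,Y)\sim\mu$.

A strategy for $G^n$ receives $(X^n,Y^n)\sim\mu^{\otimes n}$ and returns
$(A^n,B^n)$. Coordinate $i$ is \emph{lost} if $V(X_i,Y_i,A_i,B_i)=0$. For
$S\subseteq[n]$, let $F_S$ be the number of lost coordinates in $S$.

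\subsection{Tracial strategies and aborts}

Let $\cM$ be a von Neumann algebra with a normal semifinite faithful trace
$\tau$. The Hilbert space $L^2(\cM)$ has norm
$\|\psi\|=\tau(\psi^*\psi)^{1/2}$, and $\cM$ acts on it by left and right
multiplication. These two actions commute. For $H,K\in\cM$, put
\[
 [H,K]_\psi=\tau(\psi^*H\psi K).
\]
This form is bilinear, is nonnegative when $H,K\ge0$, and has
$[1,1]_\psi=\|\psi\|^2$. For $L,T\in\cM$, cyclicity of the trace gives
\begin{equation}\label{eq:rule}
 [H,K]_{L\psi T^*}=[L^*HL,\,T^*KT]_\psi.
\end{equation}

A \emph{tracial strategy} consists of a unit vector $\psi\in L^2(\cM)$ and
POVMs in $\cM$, with correlation $[A^x_a,B^y_b]_\psi$. It is a
commuting-operator strategy in which Alice acts on the left and Bob on the
right. Tracial strategies are closed under independent parallel play, by
tensor products. They are also closed under finite shared randomness, by
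direct sums with weighted traces.

\begin{Fact}[Lin~\cite{Lin23}]\label{fact:lin}
For finite question and answer sets, every commuting-operator correlation is
a limit of correlations of tracial strategies.
\end{Fact}

An \emph{aborting strategy} for $G^m$ is a tracial strategy in which each
player has one extra outcome, called abort. It is described by $\psi$ and
positive operators $H^{x^m}_{a^m},K^{y^m}_{b^m}\in\cM$ such that
\[
 H^{x^m}:=\sum_{a^m}H^{x^m}_{a^m}\le1,
 \qquad
 K^{y^m}:=\sum_{b^m}K^{y^m}_{b^m}\le1.
\]
Let $P=\E[H^{X^m},K^{Y^m}]_\psi$ be the probability that neither player
aborts. We always assume $P>0$. The \emph{cost} and the \emph{loss} of the
strategy are
\begin{equation}\label{eq:cost-loss}
 t=\frac{\ln(1/P)}m,
 \qquad
 f=\E\left[\frac{F_{[m]}}m\;\middle|\;\text{neither player aborts}\right].
\end{equation}

\subsection{Operator facts}

The next three facts are known. Appendix~\ref{app:facts} proves them in the
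generality that we need. Write $|u|=(u^*u)^{1/2}$, and let $h(z)=z\ln z$ with
$h(0)=0$.

\begin{Fact}\label{fact:modulus}
For $u,v\in L^2(\cM)$, we have $\bigl\||u|-|v|\bigr\|\le\sqrt2\,\|u-v\|$.
\end{Fact}

\begin{Fact}\label{fact:povm}
Let $T$ and finitely many $H_a\ge0$ lie in a von Neumann algebra, with
$T^*T=\sum_aH_a$. Then the algebra contains a POVM $\{A_a\}_a$ with
$T^*A_aT=H_a$ for all $a$.
\end{Fact}

Let $E_{jk}$ denote matrix units. Put
$\cM_\infty=\cM\,\overline\otimes\,B(\ell^2(\mathbb N_0))$, with trace
$\tau\otimes\operatorname{Tr}$. We identify $\cM$ and $L^2(\cM)$ with the
corners $\cM\otimes E_{00}$ and $L^2(\cM)\otimes E_{00}$.

\begin{Fact}[Resolvent purification~\cite{OAI26a}]\label{fact:resolvent}
There is a map $\Gamma$ from the positive contractions in $\cM$ to
$\cM_\infty$ with $\Gamma(H)^*\Gamma(H)=H$ and the following property. If $H$
is a random positive contraction with finitely many values and mean $\bar H$,
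then
\[
 \E\,\bigl(\Gamma(H)-\Gamma(\bar H)\bigr)^*\bigl(\Gamma(H)-\Gamma(\bar H)\bigr)
 \le\E\,h(H)-h(\bar H).
\]
\end{Fact}

\subsection{Probability and polynomial facts}

\begin{Fact}\label{fact:hellinger}
Let $(X^m,Y^m)\sim\mu^{\otimes m}$, and condition on an event of probability
$P$, possibly involving further randomness. Let $Q$ be the average over $i$
of the conditional distribution of $(X_i,Y_i)$. Then
\[
 \sum_{x,y}\bigl(\sqrt{Q(x,y)}-\sqrt{\mu(x,y)}\bigr)^2
 \le D(Q\Vert\mu)\le\frac{\ln(1/P)}m.
\]
\end{Fact}
Here $D$ is relative entropy in nats. The first inequality is the usual
comparison with Hellinger distance. The second follows from convexity and
from superadditivity of $D$ with respect to a product distribution.

\begin{Fact}[Hoeffding~\cite{Hoe63}]\label{fact:hoeffding}
Mark a fraction $\Theta$ of $[n]$, and choose a uniformly random subset of
size $k$. Its marked fraction exceeds $\Theta+s$ with probability at most
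$e^{-2ks^2}$, for every $s>0$. The same bound holds for falling below
$\Theta-s$.
\end{Fact}

\begin{Fact}\label{fact:chebyshev}
The Chebyshev polynomial $T_d$ satisfies $|T_d|\le1$ on $[0,1]$ and
$|T_d|\le4^d$ on $[0,2]$. If $0<\delta\le1$ and $z\ge1+\delta/4$, then
$T_d(z)^2\ge\frac14e^{d\sqrt\delta}$.
\end{Fact}
The last two bounds follow from
$2T_d(z)=(z+\sqrt{z^2-1})^d+(z-\sqrt{z^2-1})^d$ and
$1+\sqrt{\delta/2}\ge e^{\sqrt\delta/2}$.

\section{Main result}\label{sec:main}

For $0<\delta\le\varepsilon\le1$, define
\begin{equation}\label{eq:kappa}
 \ell=\ln\frac{2|\cA|}{\delta},
 \qquad
 \kappa(\varepsilon,\delta)=2^{-42}\,\frac{\delta^{9/2}}{\varepsilon^2\,\ell}.
\end{equation}

\begin{Thm}[Threshold parallel repetition]\label{thm:main}
Let $G$ be a game with $\co(G)=1-\varepsilon$, and let
$0<\delta\le\varepsilon$. For every $n\ge1$ and every commuting-operator
strategy for $G^n$,
\[
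 \Pr\bigl[F_{[n]}\le(\varepsilon-\delta)n\bigr]
 \le e^{-\kappa(\varepsilon,\delta)n}.
\]
\end{Thm}

By symmetry between the players, $|\cA|$ may be replaced by $|\cB|$.

\subsection{Proof overview}

Suppose that the threshold is reached with probability greater than
$e^{-\lambda n}$, where $\lambda=\kappa(\varepsilon,\delta)$. By
Fact~\ref{fact:lin} and independent repetition, we may assume that the
strategy is tracial and that $n$ is arbitrarily large. We will derive a
strategy for $G$ that loses with probability less than $\varepsilon$.

\subsubsection*{Replacing the threshold by local aborts (Section~\ref{sec:aborts})}
We reserve a small set $S$ of coordinates and reweight the outcomes by
$q(F_S)^2$, where $q$ is a Chebyshev polynomial of degree about
$\lambda n/\sqrt\delta$. The players can implement this weight by aborting.
On the remaining coordinates, the loss is asymptotically at most
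$\varepsilon-\delta/8$ and the cost is $t=O(\lambda\ell/\sqrt\delta)$.

\subsubsection*{Selecting a coordinate (Section~\ref{sec:coordinate})}
We represent a random coordinate of the aborting strategy by local POVMs and
vectors $\varphi_{xy}$. These vectors depend on both questions, so they do
not yet form a strategy. We show that $\varphi_{xy}$ is within mean squared
distance $t$ of a vector $u_x$ known to Alice, and also of a vector $v_y$
known to Bob.

\subsubsection*{A strategy without aborts (Section~\ref{sec:rounding})}
The players share many copies of a fixed state. Alice tests each copy using
$u_x$, and Bob tests each copy using $v_y$. Their first accepted copies
usually coincide, and that copy is then close to $\varphi_{xy}$. The square
root of the loss increases by $O(t^{1/4})$.

\subsubsection*{Comparing the bounds (Section~\ref{sec:proof})}
The first step lowers the square root of the loss by at least
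$\delta/(16\sqrt\varepsilon)$, and the other two raise it by $O(t^{1/4})$.
Hence $t=\Omega(\delta^4/\varepsilon^2)$, which is incompatible with the
choice of $\lambda$.

\section{Replacing the threshold by local aborts}\label{sec:aborts}

\subsection{Polynomial weights}

\begin{Lem}\label{lem:weights}
Fix a tracial strategy for $G^n$ and a set $S\subseteq[n]$ of size $k<n$. Let
$1\le d\le k$, and let $q$ be a real polynomial of degree at most $d$ with
$|q|\le1$ on $\{0,\ldots,k\}$. Then there are an integer
$N\le(ek|\cA|/d)^d$ and an aborting strategy for the coordinates outside $S$
such that
\begin{equation}\label{eq:weights}
 \E\bigl[g\cdot\one\{\text{neither player aborts}\}\bigr]
 =\frac{\E\bigl[g\cdot q(F_S)^2\bigr]}{4^dN^3}
\end{equation}
for every function $g$ of the questions and answers outside $S$. The
expectation on the right refers to the original strategy.
\end{Lem}

\begin{proof}
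Newton's formula gives $q(F)=\sum_{j=0}^dc_j\binom Fj$, where
$c_j=\sum_{i=0}^j(-1)^{j-i}\binom jiq(i)$. In particular, $|c_j|\le2^d$. The
number $\binom{F_S}j$ counts the $j$-subsets of $S$ in which every coordinate
is lost.

Let $\iota$ range over the pairs $(I,a'_I)$ with $I\subseteq S$, $|I|\le d$,
and $a'_I\in\cA^I$. The number $N$ of such pairs is at most $(ek|\cA|/d)^d$.
For fixed questions $(x_S,y_S)$, define $\alpha,\beta\in\mathbb R^N$ by
\[
 \alpha_\iota=\frac{\one\{a_I=a'_I\}}{\sqrt N},
 \qquad
 \beta_\iota=\frac{c_{|I|}}{2^d\sqrt N}
 \prod_{i\in I}\bigl(1-V(x_i,y_i,a'_i,b_i)\bigr).
\]
The vector $\alpha$ does not depend on Bob's answers, and $\beta$ does not
depend on Alice's. Both have norm at most one, and
$\langle\alpha,\beta\rangle=q(F_S)/(2^dN)$.

The players sample $(X_S,Y_S)$ with shared randomness and run the original
strategy. They additionally share the unit vector $1$ in $L^2$ of the
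$N\times N$ matrices with normalized trace. On this system, Alice measures
the effect $\alpha\alpha^{\mathsf T}$ and Bob measures the effect
$\beta\beta^{\mathsf T}$. Each aborts on the complementary outcome. Given all
questions and answers, the probability that neither aborts is
$\langle\alpha,\beta\rangle^2/N=q(F_S)^2/(4^dN^3)$, which
proves~\eqref{eq:weights}.
\end{proof}

\subsection{Choosing the polynomial}

\begin{Lem}\label{lem:threshold}
Let $0<\delta\le\varepsilon\le1$, and let $\lambda>0$ satisfy
$48\lambda\delta^{-5/2}\le\delta/(8\varepsilon)$. Suppose that, for
infinitely many $n$, some tracial strategy for $G^n$ satisfies
$\Pr[F_{[n]}\le(\varepsilon-\delta)n]\ge e^{-\lambda n}$. Then there is a
sequence of aborting strategies whose losses and costs satisfy
\[
 \limsup f\le\varepsilon-\frac\delta8,
 \qquad
 \limsup t\le\frac{56\,\lambda\ell}{\sqrt\delta}.
\]
\end{Lem}

\begin{proof}
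All limits are taken along the given values of $n$. Set
\[
 d=\left\lceil\frac{2\lambda n}{\sqrt\delta}\right\rceil,
 \qquad
 k=\left\lceil\frac{24d}{\delta^2}\right\rceil,
 \qquad
 m=n-k.
\]
Then $\lim k/n=48\lambda\delta^{-5/2}\le\delta/(8\varepsilon)\le1/8$. Choose
a uniformly random set $S$ of size $k$, independently of the play, and put
\[
 \Theta=\frac{F_{[n]}}n,
 \qquad
 W=T_d\left(1+\varepsilon-\frac\delta2-\frac{F_S}k\right)^2.
\]
The argument of $T_d$ lies in $[0,2]$, so $W\le16^d$. Given the play,
Fact~\ref{fact:hoeffding} bounds the probability of each of the events
$F_S/k>\Theta+\delta/4$ and $F_S/k<\Theta-\delta/4$ by
$e^{-k\delta^2/8}\le e^{-3d}\le16^{-d}$.

\proofstep{Choice of $S$.}
Suppose that $\Theta\le\varepsilon-\delta$. With probability at least $1/2$
over $S$, the argument of $T_d$ is then at least $1+\delta/4$.
Fact~\ref{fact:chebyshev} therefore gives
\[
 \E W\ge e^{-\lambda n}\cdot\frac12\cdot\frac14e^{d\sqrt\delta}
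 \ge\frac{e^{\lambda n}}8.
\]
Let $\mathcal E$ be the event $\Theta>\varepsilon-\delta/4$. On $\mathcal E$,
the argument of $T_d$ lies in $[0,1]$ except with probability $16^{-d}$ over
$S$. Thus $\E[W\one_{\mathcal E}]\le2$. By averaging, we can fix $S$ so that
\begin{equation}\label{eq:choice-S}
 \E W\ge\frac{e^{\lambda n}}{24}\bigl(1+\E[W\one_{\mathcal E}]\bigr),
\end{equation}
where expectations from now on are for this fixed $S$. Apply
Lemma~\ref{lem:weights} with
$q(F)=4^{-d}T_d(1+\varepsilon-\delta/2-F/k)$.

\proofstep{Loss.}
Outside $\mathcal E$, at most $(\varepsilon-\delta/4)n$ coordinates are lost.
By \eqref{eq:weights} and \eqref{eq:choice-S},
\[
 f=\frac{\E[W\,F_{[n]\setminus S}]}{m\,\E W}
 \le\Bigl(\varepsilon-\frac\delta4\Bigr)\frac nm+24e^{-\lambda n}.
\]
The bound on $\limsup f$ follows from
$\varepsilon-\delta/4\le(\varepsilon-\delta/8)(1-\delta/(8\varepsilon))$.

\proofstep{Cost.}
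For large $n$, \eqref{eq:choice-S} gives $\E W\ge1$. Hence
$P=64^{-d}N^{-3}\,\E W\ge(4ek|\cA|/d)^{-3d}$. Since $k/d\to24/\delta^2$,
\[
 \limsup t\le\frac87\cdot3\cdot\frac{2\lambda}{\sqrt\delta}
 \,\ln\frac{96e|\cA|}{\delta^2}.
\]
The logarithm is at most $\ln(24e)+2\ell\le8.1\,\ell$, because $\ell\ge\ln2$.
This proves the bound on $\limsup t$.
\end{proof}

\section{Selecting a coordinate}\label{sec:coordinate}

Given POVMs $\{A^x_a\}$ and $\{B^y_b\}$ for $G$ in an algebra $\cN$ with a
normal semifinite faithful trace, define
\begin{equation}\label{eq:seminorm}
 \|\zeta\|_{xy}^2=\sum_{a,b:\,V(x,y,a,b)=0}[A^x_a,B^y_b]_\zeta
 \qquad(\zeta\in L^2(\cN)).
\end{equation}
This is a seminorm, and $\|\zeta\|_{xy}\le\|\zeta\|$. For a unit vector, its
square is the probability of losing on questions $(x,y)$. We write $\E_\mu$
for expectation over $(x,y)\sim\mu$.

In this section, fix an aborting strategy for $G^m$ with algebra $\cM$,
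vector $\psi$, and parameters $P,t,f$ as in~\eqref{eq:cost-loss}.

\begin{construction}[Vectors for one coordinate]\label{con:vectors}
Choose $i$ uniformly from $[m]$, and let $Z=(i,X_{<i},Y_{>i})$. The pair
$(X_i,Y_i)$ has distribution $\mu$ and is independent of $Z$. For each value
$z$ of positive probability, define
\begin{align*}
 H_a(z,x)&=\E\Bigl[\sum_{a^m:\,a_i=a}H^{X^m}_{a^m}\;\Big|\;Z=z,\ X_i=x\Bigr],
 &H(z,x)&=\sum_aH_a(z,x),\\
 K_b(z,y)&=\E\Bigl[\sum_{b^m:\,b_i=b}K^{Y^m}_{b^m}\;\Big|\;Z=z,\ Y_i=y\Bigr],
 &K(z,y)&=\sum_bK_b(z,y).
\end{align*}
Each player estimates the other's operator by
\[
 \bar H(z,y)=\sum_x\mu(x\mid y)H(z,x),
 \qquad
 \bar K(z,x)=\sum_y\mu(y\mid x)K(z,y).
\]
Let $\cN=\bigoplus_z\cM_\infty$, with the trace on summand $z$ multiplied by
$\Pr[Z=z]/P$. Define vectors in $L^2(\cN)$ by
\begin{align*}
 \varphi_{xy}&=\bigoplus_z\Gamma(H(z,x))\,\psi\,\Gamma(K(z,y))^*,\\
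 u_x&=\bigoplus_z\Gamma(H(z,x))\,\psi\,\Gamma(\bar K(z,x))^*,\\
 v_y&=\bigoplus_z\Gamma(\bar H(z,y))\,\psi\,\Gamma(K(z,y))^*.
\end{align*}
Finally, use Fact~\ref{fact:povm} to choose POVMs
$A^x_a=\bigoplus_zA^x_a(z)$ and $B^y_b=\bigoplus_zB^y_b(z)$ such that
\begin{align*}
 \Gamma(H(z,x))^*A^x_a(z)\,\Gamma(H(z,x))&=H_a(z,x),\\
 \Gamma(K(z,y))^*B^y_b(z)\,\Gamma(K(z,y))&=K_b(z,y).
\end{align*}
\end{construction}

\begin{Lem}\label{lem:coordinate}
Construction~\ref{con:vectors} satisfies $\E_\mu\|\varphi_{xy}\|_{xy}^2=f$ and
\begin{gather}
 \E_\mu\|u_x\|^2\le1,\qquad \E_\mu\|v_y\|^2\le1,\qquad
 \E_\mu\bigl(\|\varphi_{xy}\|-1\bigr)^2\le t,\label{eq:norms}\\
 \E_\mu\|\varphi_{xy}-u_x\|^2\le t,\qquad
 \E_\mu\|\varphi_{xy}-v_y\|^2\le t.\label{eq:close}
\end{gather}
\end{Lem}

\begin{proof}
For $0\le j\le m$, put
\[
 C_j=(X_{\le j},Y_{>j}),\qquad
 \mathsf H_j=\E[H^{X^m}\mid C_j],\qquad
 \mathsf K_j=\E[K^{Y^m}\mid C_j].
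\]
When the selected coordinate is $i$, the pair $(Z,X_i)$ amounts to $C_i$, and
$(Z,Y_i)$ amounts to $C_{i-1}$. Independence of the coordinates gives
\begin{equation}\label{eq:identify}
\begin{aligned}
 H(Z,X_i)&=\mathsf H_i,&
 \bar H(Z,Y_i)&=\mathsf H_{i-1}=\E[\mathsf H_i\mid C_{i-1}],\\
 K(Z,Y_i)&=\mathsf K_{i-1},&
 \bar K(Z,X_i)&=\mathsf K_i=\E[\mathsf K_{i-1}\mid C_i].
\end{aligned}
\end{equation}
Given $C_j$, the strings $X^m$ and $Y^m$ are independent. By bilinearity,
\begin{equation}\label{eq:mass}
 \E[\mathsf H_j,\mathsf K_j]_\psi=P\qquad(0\le j\le m).
\end{equation}

\proofstep{Loss and norms.}
The strings $X^m$ and $Y^m$ are also independent given $(Z,X_i,Y_i)$. The
conditional distribution of $X^m$ does not depend on $Y_i$, and that of $Y^m$
does not depend on $X_i$. Therefore, whenever $\mu(x,y)>0$,
\[
 [H_a(z,x),K_b(z,y)]_\psi
 =\Pr[\text{neither aborts},\,A_i=a,\,B_i=b\mid Z=z,\,X_i=x,\,Y_i=y].
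\]
By \eqref{eq:rule} and the choice of the trace on $\cN$, it follows that
\[
 \mu(x,y)\,[A^x_a,B^y_b]_{\varphi_{xy}}
 =\Pr[(X_i,Y_i,A_i,B_i)=(x,y,a,b)\mid\text{neither aborts}].
\]
Summing over the losing tuples gives $\E_\mu\|\varphi_{xy}\|_{xy}^2=f$.
Summing over $a,b$ instead gives $\mu(x,y)\|\varphi_{xy}\|^2=Q(x,y)$, with
$Q$ as in Fact~\ref{fact:hellinger}. That fact proves the last bound
in~\eqref{eq:norms}. The first two hold with equality, by \eqref{eq:rule},
\eqref{eq:identify}, and \eqref{eq:mass}.

\proofstep{Distance to $v_y$.}
Define $\Phi_j=\E[h(\mathsf H_j),\mathsf K_j]_\psi$ and
$D_i=\Gamma(\mathsf H_i)-\Gamma(\mathsf H_{i-1})$. By \eqref{eq:rule} and
\eqref{eq:identify},
\[
 \E_\mu\|\varphi_{xy}-v_y\|^2
 =\frac1{mP}\sum_{i=1}^m\E[D_i^*D_i,\mathsf K_{i-1}]_\psi.
\]
Condition on $C_{i-1}$. Then $\mathsf K_{i-1}$ is a fixed positive operator,
and $\mathsf H_i$ has mean $\mathsf H_{i-1}$. Fact~\ref{fact:resolvent} yields
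\[
 \E[D_i^*D_i,\mathsf K_{i-1}]_\psi
 \le\E[h(\mathsf H_i),\mathsf K_{i-1}]_\psi-\Phi_{i-1}.
\]
In the first term on the right, condition on $C_i$ instead. Now
$h(\mathsf H_i)$ is fixed and $\mathsf K_{i-1}$ has mean $\mathsf K_i$, so
this term equals $\Phi_i$. The sum therefore telescopes:
\[
 \E_\mu\|\varphi_{xy}-v_y\|^2\le\frac{\Phi_m-\Phi_0}{mP}.
\]
For $0\le z\le1$, the tangent to the convex function $h$ at $P$ gives
$z\ln P+z-P\le h(z)\le0$. Using \eqref{eq:mass} and
$[1,\mathsf K_j]_\psi\le1$, we obtain $P\ln P\le\Phi_j\le0$ for every $j$.
Hence $\E_\mu\|\varphi_{xy}-v_y\|^2\le t$.

\proofstep{Distance to $u_x$.}
Define $\Psi_j=\E[\mathsf H_j,h(\mathsf K_j)]_\psi$, which likewise lies in
$[P\ln P,0]$. Apply Fact~\ref{fact:resolvent} to $\mathsf K_{i-1}$ given
$C_i$, and then average $\mathsf H_i$ given $C_{i-1}$. This gives
\[
 \E_\mu\|\varphi_{xy}-u_x\|^2
 \le\frac1{mP}\sum_{i=1}^m
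   \bigl(\E[\mathsf H_i,h(\mathsf K_{i-1})]_\psi-\Psi_i\bigr)
 =\frac{\Psi_0-\Psi_m}{mP}\le t.\qedhere
\]
\end{proof}

\section{A strategy without aborts}\label{sec:rounding}

\subsection{Smooth spectral labels}

Fix $0<\eta\le1$. Let $(\mathbf e_j)_{j\in\mathbb Z}$ be the standard basis
of $\ell^2(\mathbb Z)$, and define $\Lambda\mathbf e_j=e^{\eta j}\mathbf e_j$
on finitely supported vectors. For $r>0$, write $\ln r=\eta(j+\vartheta)$
with $j\in\mathbb Z$ and $0\le\vartheta<1$, and put
\[
 w(r)=\cos(\pi\vartheta/2)\,\mathbf e_j+\sin(\pi\vartheta/2)\,\mathbf e_{j+1}.
\]
Also put $w(0)=0$, and let $w_j(r)$ denote the $j$th entry of $w(r)$. For
$r,s\ge0$, define
\[
 \chi(r,s)=\langle\Lambda w(r),w(s)\rangle=\chi(s,r),
 \qquad
 \Delta(r,s)=2\eta r+\frac\pi\eta|r-s|.
\]

\begin{Lem}\label{lem:labels}
For all $r,s\ge0$,
\[
 |\chi(r,s)-r|\le\Delta(r,s),
 \qquad
 \|\Lambda w(r)\|^2-\chi(r,s)^2\le\Delta(r,s)^2.
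\]
\end{Lem}

\begin{proof}
The case $r=0$ is immediate, so let $r>0$. The two eigenvalues of $\Lambda$
that occur in $w(r)$ are within a factor $e^\eta$ of $r$. Hence
$\|\Lambda w(r)-rw(r)\|\le(e^\eta-1)r\le2\eta r$.

We next check that $r\|w(r)-w(s)\|\le(\pi/\eta)|r-s|$. As a function of
$\ln r$, the vector $w(r)$ is Lipschitz with constant $\pi/(2\eta)$. If
$s\ge r/2$, the claim follows from $r|\ln r-\ln s|\le2|r-s|$. If $s<r/2$, it
follows from $\|w(r)-w(s)\|\le\sqrt2$, $r\le2|r-s|$, and $2\sqrt2\le\pi/\eta$.
The two estimates together give
\[
 \|\Lambda w(r)-rw(s)\|\le\Delta(r,s).
\]
For $s>0$, the vector $w(s)$ has norm one, so the square of the left side is
\[
 \bigl(\|\Lambda w(r)\|^2-\chi(r,s)^2\bigr)+\bigl(\chi(r,s)-r\bigr)^2.
\]
Both summands are nonnegative, which proves both claims. For $s=0$, we have
$\chi(r,0)=0$, $\|\Lambda w(r)\|\le\Delta(r,0)$, and $r\le\Delta(r,0)$.
\end{proof}

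\subsection{Sampling the state}

\begin{Lem}\label{lem:rounding}
Let $\cN$ have a normal semifinite faithful trace $\tau$, and let $\{A^x_a\}$
and $\{B^y_b\}$ be POVMs in $\cN$. If $\varphi_{xy},u_x,v_y\in L^2(\cN)$
satisfy \eqref{eq:norms} and \eqref{eq:close} for some $t\ge0$, then
\[
 \sqrt{1-\co(G)}\le\sqrt f+31\,t^{1/4},
 \qquad\text{where } f=\E_\mu\|\varphi_{xy}\|_{xy}^2.
\]
\end{Lem}

\begin{proof}
The claim is trivial for $t\ge1/16$, so assume $t<1/16$.

\proofstep{Reduction to finite spectra.}
In the polar decomposition of $u_x$, replace $|u_x|$ by $g(|u_x|)$. Here $g$
is a step function with finitely many values that vanishes near zero and
satisfies $0\le g(r)\le r$. Do the same for $v_y$. This does not increase the
norms, and a suitable $g$ moves all the vectors by arbitrarily little. The
hypotheses then hold with an arbitrarily small increase in $t$.

By continuity of the conclusion in $t$, we may thus assume that $0<t<1/16$
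and that all $|u_x|$ and $|v_y|$ have finite spectra and supports of finite
trace. Let $\Pi\ne0$ be a projection of finite trace that dominates all these
supports. Write $u_x=U_x|u_x|$ for the polar decomposition, and set
$\eta=2t^{1/4}\le1$.

\proofstep{One trial.}
Choose a finite set $J\subset\mathbb Z$ that contains $0$ and the support of
$w(r)$ for every eigenvalue $r$ of any $|u_x|$ or $|v_y|$. In
$\cN\otimes B(\ell^2(J))$, with trace $\tau\otimes\operatorname{Tr}$, define
\[
 \xi=\sum_{j\in J}e^{\eta j}\,\Pi\otimes E_{jj},\qquad
 L_x=\sum_{j\in J}U_xw_j(|u_x|)\otimes E_{0j},\qquad
 T_y=\sum_{j\in J}w_j(|v_y|)\otimes E_{0j}.
\]
Since $\sum_jw_j(r)^2\le1$, both $L_x$ and $T_y$ are contractions. A trial
uses the state $\xi/\|\xi\|$. Alice \emph{accepts with answer $a$} according
to the effect $L_x^*(A^x_a\otimes1)L_x$, and rejects according to
$1-L_x^*L_x$. Bob does the same with $T_y^*(B^y_b\otimes1)T_y$ and
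$1-T_y^*T_y$.

Fix $(x,y)$. Write $|u_x|=\sum_rr\,p_r$ and $|v_y|=\sum_ss\,p'_s$, where the
spectral projections, including those for the eigenvalue zero, satisfy
$\sum_rp_r=\sum_sp'_s=\Pi$. The vectors $p_rp'_s$ are pairwise orthogonal in
$L^2(\cN)$ and have squared norms $\nu(r,s)=\tau(p_rp'_s)$. Multiplication
gives
\[
 L_x\,\xi\,T_y^*=\zeta_{xy}\otimes E_{00},
 \qquad
 \zeta_{xy}=U_x\sum_{r,s}\chi(r,s)\,p_rp'_s.
\]
By \eqref{eq:rule}, the probability that both players accept with answers
$(a,b)$ is $[A^x_a,B^y_b]_{\zeta_{xy}}/\|\xi\|^2$. The probabilities that
Alice accepts, that Bob accepts, and that both accept are, after
multiplication by $\|\xi\|^2$,
\[
 \alpha=\sum_{r,s}\nu(r,s)\|\Lambda w(r)\|^2,\qquad
 \beta=\sum_{r,s}\nu(r,s)\|\Lambda w(s)\|^2,\qquad
 \gamma=\|\zeta_{xy}\|^2=\sum_{r,s}\nu(r,s)\chi(r,s)^2.
\]
Here we used $w(0)=0$ and $U_x^*U_xp_r=p_r$ for $r>0$.

\proofstep{Accuracy of one trial.}
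We have $u_x=U_x\sum_{r,s}r\,p_rp'_s$. By Lemma~\ref{lem:labels}, both
$\|\zeta_{xy}-u_x\|^2$ and $\alpha-\gamma$ are therefore at most
\[
 \sum_{r,s}\nu(r,s)\Delta(r,s)^2
 \le\Bigl(2\eta\|u_x\|+\frac\pi\eta\bigl\||u_x|-|v_y|\bigr\|\Bigr)^2.
\]
The inequality uses $\sum\nu(r,s)r^2=\|u_x\|^2$ and
$\sum\nu(r,s)(r-s)^2=\bigl\||u_x|-|v_y|\bigr\|^2$. Exchanging $r$ and $s$
bounds $\beta-\gamma$ in the same way, with $\|v_y\|$ in place of $\|u_x\|$.
By \eqref{eq:close} and Fact~\ref{fact:modulus},
$\E_\mu\bigl\||u_x|-|v_y|\bigr\|^2\le8t$. The triangle inequality in
$L^2(\mu)$ now gives
\begin{equation}\label{eq:theta}
 \E_\mu\|\zeta_{xy}-u_x\|^2\le\theta^2,\qquad
 \E_\mu(\alpha-\gamma)\le\theta^2,\qquad
 \E_\mu(\beta-\gamma)\le\theta^2,
\end{equation}
where
$\theta=2\eta+\pi\sqrt{8t}/\eta=(4+\sqrt2\,\pi)t^{1/4}\le8.5\,t^{1/4}$.

\proofstep{The strategy.}
The players perform $R$ independent trials. Each returns the answer from
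their own first accepted trial, or a fixed answer if there is none. This is a
tracial strategy for $G$. Put $\sigma=\alpha+\beta-\gamma$, so that both
players reject a given trial with probability $1-\sigma/\|\xi\|^2$. We count
only the plays in which their first accepted trials coincide. If $\sigma>0$,
the winning probability on $(x,y)$ is then at least
\[
 \sum_{j=0}^{R-1}\Bigl(1-\frac{\sigma}{\|\xi\|^2}\Bigr)^j\,
 \frac{\gamma-\|\zeta_{xy}\|_{xy}^2}{\|\xi\|^2}
 \;\xrightarrow[R\to\infty]{}\;1-\varrho_{xy},
 \qquad
 \varrho_{xy}=\frac{\sigma-\gamma+\|\zeta_{xy}\|_{xy}^2}{\sigma}.
\]
Set $\varrho_{xy}=1$ if $\sigma=0$. Then $1-\co(G)\le\E_\mu\varrho_{xy}$.

\proofstep{Error bound.}
Since $\|\zeta_{xy}\|_{xy}^2\le\gamma\le\sigma$, we have
$0\le\varrho_{xy}\le1$ and
\[
 \varrho_{xy}\|\zeta_{xy}\|^2
 \le(\alpha-\gamma)+(\beta-\gamma)+\|\zeta_{xy}\|_{xy}^2.
\]
Write $1=\|\zeta_{xy}\|+(1-\|\zeta_{xy}\|)$ and use the triangle inequality
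and \eqref{eq:theta} to get
\[
 (\E_\mu\varrho_{xy})^{1/2}
 \le\sqrt2\,\theta+\bigl(\E_\mu\|\zeta_{xy}\|_{xy}^2\bigr)^{1/2}
 +\bigl(\E_\mu(1-\|\zeta_{xy}\|)^2\bigr)^{1/2}.
\]
By \eqref{eq:close} and \eqref{eq:theta}, the root mean square of
$\|\zeta_{xy}-\varphi_{xy}\|$ is at most $\theta+\sqrt t$. The second term
above is thus at most $\sqrt f+\theta+\sqrt t$. By \eqref{eq:norms}, the
third is at most $\theta+2\sqrt t$. Finally, $\sqrt t\le t^{1/4}/2$, so
\[
 \sqrt{1-\co(G)}\le\sqrt f+(2+\sqrt2)\theta+3\sqrt t
 \le\sqrt f+31\,t^{1/4}.\qedhere
\]
\end{proof}

\section{Proof of the threshold theorem}\label{sec:proof}

\subsection{A bound for aborting strategies}

\begin{Prop}\label{prop:post}
Every aborting strategy for $G^m$ with loss $f$ and cost $t$ satisfies
\[
 \sqrt{1-\co(G)}\le\sqrt f+31\,t^{1/4}.
\]
\end{Prop}

\begin{proof}
Lemma~\ref{lem:coordinate} shows that Construction~\ref{con:vectors} meets
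the hypotheses of Lemma~\ref{lem:rounding}, with the same $f$ and $t$.
\end{proof}

\subsection{The explicit rate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\lambda=\kappa(\varepsilon,\delta)$. Suppose that, for some $n_0$, a
commuting-operator strategy for $G^{n_0}$ satisfies
\[
 \Pr[F_{[n_0]}\le(\varepsilon-\delta)n_0]>e^{-\lambda n_0}.
\]
This probability is a linear function of the correlation. By
Fact~\ref{fact:lin}, some tracial strategy satisfies the same strict
inequality. Playing it independently on blocks of $n_0$ coordinates gives
$\Pr[F_{[n]}\le(\varepsilon-\delta)n]\ge e^{-\lambda n}$ for every multiple
$n$ of $n_0$.

Since $\delta\le\varepsilon$ and $\ell\ge\ln2$,
\[
 48\lambda\delta^{-5/2}
 =\frac{48\cdot2^{-42}\,\delta^2}{\varepsilon^2\ell}
 \le\frac\delta{8\varepsilon}.
\]
Lemma~\ref{lem:threshold} therefore gives aborting strategies with
$\limsup f\le\varepsilon-\delta/8$ and
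$\limsup t\le56\cdot2^{-42}\delta^4/\varepsilon^2$. Applying
Proposition~\ref{prop:post} to them and passing to the limit, we obtain
\[
 \frac{\delta}{16\sqrt\varepsilon}
 \le\sqrt\varepsilon-\sqrt{\varepsilon-\delta/8}
 \le31\,\bigl(56\cdot2^{-42}\bigr)^{1/4}\frac{\delta}{\sqrt\varepsilon}.
\]
This says that $2^{42}\le56\cdot496^4$. However, the left side exceeds
$4.3\cdot10^{12}$ and the right side is less than $3.4\cdot10^{12}$, a
contradiction.
\end{proof}

\section{Consequences}\label{sec:consequences}

\subsection{Commuting-operator strategies}

\begin{Cor}\label{cor:repetition}
If $\co(G)=1-\varepsilon<1$, then for every $n\ge1$,
\[
 \co(G^n)\le
 \exp\left(-\frac{2^{-42}\,\varepsilon^{5/2}\,n}{\ln(2|\cA|/\varepsilon)}\right).
\]
\end{Cor}

\begin{proof}
Take $\delta=\varepsilon$ in Theorem~\ref{thm:main}.
\end{proof}

\begin{Cor}\label{cor:gap}
Let $0\le s<s+2\delta\le1$, and let $G_n$ be the game that is won when at
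least $(s+\delta)n$ of $n$ parallel instances of $G$ are won. If
$\co(G)\le s$, then $\co(G_n)\le e^{-\kappa(1,\delta)n}$. If
$\co(G)\ge s+2\delta$, then $\co(G_n)\ge1-e^{-2\delta^2n}$.
\end{Cor}

\begin{proof}
The first claim follows from Theorem~\ref{thm:main}, since
$\kappa(\varepsilon,\delta)\ge\kappa(1,\delta)$. For the second, play a nearly
optimal strategy independently in each coordinate and apply Hoeffding's
inequality.
\end{proof}

Now let the players exchange classical bits. Each bit is the outcome of an
instrument applied by its sender, and all of Alice's operators and their
adjoints commute with all of Bob's.

\begin{Cor}\label{cor:communication}
In the setting of Theorem~\ref{thm:main}, players who exchange at most $C$
bits, in any number of rounds, satisfy
$\Pr[F_{[n]}\le(\varepsilon-\delta)n]\le2^Ce^{-\kappa(\varepsilon,\delta)n}$.
\end{Cor}

\begin{proof}
Pad all transcripts to length $C$. Instead of communicating, the players draw
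a uniformly random transcript with shared randomness. Each runs their own
instruments as though the other's bits were the drawn ones. A player whose
own outcomes disagree with the drawn transcript answers arbitrarily. By
commutativity, every pair of answers occurs with at least $2^{-C}$ times its
original probability. Theorem~\ref{thm:main} applies to this strategy.
\end{proof}

\subsection{Finite-dimensional strategies}

\begin{Cor}\label{cor:finite}
Let $\omega^*(G)=1-\varepsilon$ and $0<\delta\le\varepsilon$. Every
finite-dimensional tensor-product strategy for $G^n$ satisfies
$\Pr[F_{[n]}\le(\varepsilon-\delta)n]\le e^{-\kappa(\varepsilon,\delta)n}$.
\end{Cor}

\begin{proof}
Such a strategy is tracial for a matrix algebra: regard the state as a square
matrix and transpose Bob's operators. Conversely, a tracial strategy on a
finite-dimensional algebra is a mixture of finite-dimensional tensor-product
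strategies.

The constructions of Section~\ref{sec:aborts} keep $\cM$ finite-dimensional.
The algebra $\cN$ of Construction~\ref{con:vectors} is then a finite direct
sum of type~I factors, so the algebra $\Pi\cN\Pi$ in the proof of
Lemma~\ref{lem:rounding} is finite-dimensional. The vector $\xi$ and all
acceptance effects lie in $\Pi\cN\Pi\otimes B(\ell^2(J))$. The strategy built
there is therefore finite-dimensional, and Proposition~\ref{prop:post} holds
for these aborting strategies with $\omega^*$ in place of $\co$. The proof of
Theorem~\ref{thm:main} now applies without Fact~\ref{fact:lin}.
\end{proof}

\appendix
\section{Proofs of the operator facts}\label{app:facts}

\subsection{Moduli and measurements}

\begin{proof}[Proof of Fact~\ref{fact:modulus}]
For self-adjoint $S,T$ in $L^2$, splitting into positive and negative parts
gives
\[
 \tau(|S||T|)-\tau(ST)=2\tau(S_+T_-)+2\tau(S_-T_+)\ge0.
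\]
Hence $\bigl\||S|-|T|\bigr\|\le\|S-T\|$. Apply this in the $2\times2$
matrices over $\cM$ to
\[
 S=\begin{pmatrix}0&u^*\\u&0\end{pmatrix},
 \qquad
 T=\begin{pmatrix}0&v^*\\v&0\end{pmatrix}.
\]
The upper left entry of $|S|-|T|$ is $|u|-|v|$, and
$\|S-T\|=\sqrt2\,\|u-v\|$.
\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:povm}]
Define $C_a(T\xi)=H_a^{1/2}\xi$ on the range of $T$, and let $C_a$ vanish on
the orthogonal complement of that range. Since $H_a\le T^*T$, this defines a
contraction. It commutes with every unitary in the commutant, so it belongs
to the algebra. We have $T^*C_a^*C_aT=H_a$, and $\sum_aC_a^*C_a$ is the range
projection of $T$. Take $A_a=C_a^*C_a$, and add the complementary projection
to one of these operators.
\end{proof}

\subsection{The resolvent purification}

\begin{proof}[Proof of Fact~\ref{fact:resolvent}]
For $s>0$, let $g_s(z)=z/(z+s)$, so that $\int_0^\infty g_s(z)^2\,ds=z$ for
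$z\in[0,1]$. Fix a real orthonormal basis of $L^2(0,\infty)$ indexed by
$\mathbb N_0$, and let $\gamma_j(z)$ be the coefficients of $s\mapsto g_s(z)$
in this basis. Define
\[
 \Gamma(H)=\sum_{j\ge0}\gamma_j(H)\otimes E_{j0}.
\]
By Parseval's identity, the series converges strongly and
$\Gamma(H)^*\Gamma(H)=H$. Applied to the vector-valued functions
$s\mapsto(g_s(H)-g_s(\bar H))\xi$, Parseval's identity also gives
\begin{equation}\label{eq:parseval}
 \bigl(\Gamma(H)-\Gamma(\bar H)\bigr)^*\bigl(\Gamma(H)-\Gamma(\bar H)\bigr)
 =\int_0^\infty s^2(R_s-\bar R_s)^2\,ds,
\end{equation}
where $R_s=(H+s)^{-1}$ and $\bar R_s=(\bar H+s)^{-1}$.

Since $H+s\ge s$,
\[
 s(R_s-\bar R_s)^2\le(R_s-\bar R_s)(H+s)(R_s-\bar R_s)
 =R_s-2\bar R_s+\bar R_s(H+s)\bar R_s.
\]
The right side has expectation $\E R_s-\bar R_s$. The expectation of
\eqref{eq:parseval} is therefore at most
$\int_0^\infty s(\E R_s-\bar R_s)\,ds$. Uniformly for $z\in[0,1]$,
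\[
 \int_0^M\frac{s}{z+s}\,ds=M-z\ln M+h(z)+O(1/M).
\]
The affine terms in $z$ cancel because $\E H=\bar H$. Letting $M\to\infty$
shows that the integral equals $\E\,h(H)-h(\bar H)$.
\end{proof}

\end{document}
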